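\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{MT}{Main Theorem}
\renewcommand{\theMT}{\Alph{MT}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Stab}{Stab}
\numberwithin{equation}{section}

\title[Kato and Kuzumaki's properties for local rings]{On Kato and Kuzumaki's properties for two-dimensional local rings of mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a finite extension of the fraction field of $\Z_p[[t]]$. We prove that $K$ has Kato and Kuzumaki's property $C_1^2$, with no restriction on $p$, on the ramification of $K$, or on the singularities of the hypersurfaces. We also prove the property $C_2^1$ in degree $d$ when $p$ exceeds a bound depending only on $d$. The method applies to function fields of $p$-adic curves as well.
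\end{abstract}

\maketitle

\section{Introduction}

In \cite{KK}, Kato and Kuzumaki proposed to read the cohomological dimension of a field from its hypersurfaces of low degree. For a scheme $Z$ of finite type over a field $K$, write $N_q(Z/K)$ for the subgroup of the Milnor group $\K_q(K)$ generated by the norms from the residue fields of the closed points of $Z$. The field $K$ is called $C_i^q$ if $N_q(Z/L)=\K_q(L)$ whenever $L/K$ is finite and $Z\subset\mathbb P^n_L$ is a hypersurface of degree $d$ with $d^i\le n$. They conjectured that a field of characteristic $0$ is $C_i^q$ exactly when its cohomological dimension is at most $i+q$.

For $i=0$ this follows from the Bloch--Kato conjecture. For $i>0$ it fails over some very large fields \cite{Mer,CTM}, and the problem is to decide it over the fields of arithmetic geometry. Wittenberg \cite{Wit} proved $C_1^1$ for $p$-adic fields and totally imaginary number fields. Izquierdo \cite{Izq} settled complex function fields. Gambardella and Kartas \cite{GK} treated many iterated Laurent series fields. For the function field of a $p$-adic curve, Izquierdo and Lucchini Arteche \cite{ILA} proved $C_2^2$. They also obtained $N_2(Z/K)=\K_2(K)$ for $d\le n$ when the curve has a point over an unramified extension. See \cite{Gam} for curves over higher local fields.

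This article deals with the local counterparts of these function fields, namely the finite extensions of $\Frac\Z_p[[t]]$. They have cohomological dimension $3$ (see \cite{GO}), so the conjecture predicts the properties $C_1^2$, $C_2^1$ and $C_3^0$. The approach of \cite{ILA} uses the Tsen--Lang theorem after an extension of constants. It does not carry over, because our fields have infinite transcendence degree over $\Q_p$.

\begin{MT}\label{A}
For every prime $p$, every finite extension of $\Frac\Z_p[[t]]$ is $C_1^2$.
\end{MT}

This settles all the cases of the conjecture with $q=2$ for these fields. For $q=1$ we obtain a statement of Ax--Kochen type.

\begin{MT}\label{B}
For each $d\ge1$ there is an integer $p_0(d)$ with the following property. Let $K$ be the fraction field of a two-dimensional complete noetherian local domain of characteristic $0$, whose residue field $k$ has characteristic $p>p_0(d)$. Let $Z\subset\mathbb P^n_K$ be a hypersurface of degree $d$. Assume that $k$ is finite and $d^2\le n$, or that $k$ is algebraically closed and $d\le n$. Then $N_1(Z/K)=K^\times$.
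\end{MT}

We prove both results in a setting that includes function fields of $p$-adic curves (Theorems \ref{strong} and \ref{largep}). In particular, the hypothesis on the curve in \cite{ILA} can be dropped.

These theorems fall short of the full conjecture. We do not prove $C_3^0$, nor $C_2^1$ for small $p$, and we do not treat local rings of higher dimension.

\subsection*{Ideas of proof for Main Theorem \ref{A}}
Fix a prime $\ell$ and a symbol $\{a,b\}$. We use the entry $a$ twice.
\begin{enumerate}
\item \emph{Extract roots of $-a$.} Up to a norm, this replaces $\{a,b\}$ by a symbol $\{a',b\}$ over a field that is as high as we like in a Kummer tower. Gambardella and Kartas \cite{GK} use such towers over henselian fields.
\item \emph{Solve the problem locally, for $b$ alone.} At each valuation of the tower centred at the maximal ideal, $b$ is a norm from $Z$ modulo $\ell$-th powers. Following \cite{ELW,Wit}, we use only the Euler characteristic of $Z$. For $\ell=p$, the point is that one more Kummer tower produces a perfectoid field.
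\item \emph{Glue.} The element $b$ need not be a global norm. We show that the obstruction is killed by the product with \emph{any} element of $\K_1$, and in particular by $a'$. No duality theorem and no computation of a Tate--Shafarevich group are needed.
\end{enumerate}

\subsection*{Ideas of proof for Main Theorem \ref{B}}
We run the same argument with $1\in\K_0$ in place of $b$. The local step now asks for points of $Z$. We find them in equal characteristic and transfer them by the Ax--Kochen--Ershov principle.

\section{Notations and preliminaries}

\subsection*{Fields of interest}
Let $A$ be a complete noetherian normal local domain of characteristic $0$, with maximal ideal $\mathfrak m$. Its residue field $k$ has characteristic $p>0$ and is finite or algebraically closed. We consider two cases:
\begin{itemize}
\item[(L)] $\dim A=2$ and $K=\Frac A$;
\item[(F)] $\dim A=1$ and $K$ is the function field of a curve over $\Frac A$.
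\end{itemize}
Each class is stable under finite extensions. By normalization, case (L) covers the fields of both Main Theorems.

For $L/K$ algebraic, $\cV_L$ denotes the set of valuations of $L$, of any rank, whose ring dominates $A$. For $w\in\cV_L$ we write $\cO_w$, $\Gamma_w$, $\kappa_w$ and $L_w$ for the ring, the value group, the residue field and the henselization. Abhyankar's inequality \cite{Abh} gives
\begin{equation}\label{abh}
\dim_\Q(\Gamma_w\otimes\Q)+\operatorname{trdeg}(\kappa_w/k)\le2 .
\end{equation}

A \emph{model} is a regular integral projective $A$-scheme with function field $K$, whose reduced closed fibre is a divisor with strict normal crossings. Models exist by \cite{Lip}. The blow-up of a model at a closed point is a model.

\subsection*{Special fields and root systems}
Let $\ell$ be a prime. A field is \emph{$\ell$-special} if it is perfect and its absolute Galois group is pro-$\ell$. An \emph{$\ell$-closure} of $F$ is the fixed field, in $\overline F$, of an $\ell$-Sylow subgroup of the absolute Galois group. Suppose that $F$ is henselian, with value group $\Gamma$ and residue characteristic different from $\ell$. Then its $\ell$-closure is a tame field with value group $\Gamma\otimes\Z_{(\ell)}$ and with $\ell$-special residue field.

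A \emph{root system} of $c\in F^\times$ is a sequence $(c_j)_{j\ge0}$ in $\overline F$ with $c_0=c$ and $c_{j+1}^\ell=c_j$. It generates a field $F(c_\bullet)$.

\subsection*{Euler characteristics}
A proper scheme over a field is \emph{$\ell$-admissible} if it carries a coherent sheaf whose Euler characteristic is prime to $\ell$. This is preserved by field extensions. A hypersurface $Z\subset\mathbb P^n$ of degree $d\le n$ has $\chi(Z,\cO_Z)=1$, so it is $\ell$-admissible for every $\ell$.

Following \cite{Wit}, a field $F$ is \emph{strongly $C_1^q$} if $\chi(Z,\mathcal E)$ kills $\K_q(L)/N_q(Z/L)$ for every finite $L/F$, every proper $L$-scheme $Z$ and every coherent sheaf $\mathcal E$ on $Z$.

\subsection*{Results from the literature}
We use the following facts.
\begin{itemize}
\item[(R1)] Finite fields are strongly $C_1^0$ \cite{Wit}. Global fields of characteristic $p$ are strongly $C_1^1$ up to $p$-primary torsion \cite[\S1]{Izq}.
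\item[(R2)] Let $F$ be a tame field whose value group is divisible of rank one. Let $X$ be a proper $F$-variety. If the special fibre of every flat proper model of $X$ has a rational point, then $X(F)\ne\emptyset$ \cite[Theorem 1.2.2]{Kar}.
\item[(R3)] A tame field with divisible value group and strongly $C_1^0$ residue field is strongly $C_1^0$ \cite[Theorem C]{GK}.
\item[(R4)] A non-principal countable ultrapower of a perfectoid field of residue characteristic $p$ has a tame valuation with divisible value group and perfect residue field of characteristic $p$ \cite{JK}.
\item[(R5)] Let $F$ be henselian of rank one and mixed characteristic. Call $F$ \emph{deeply ramified} if $\Omega_{\cO_{\overline F}/\cO_F}=0$. This holds if and only if the completion of $F$ is perfectoid \cite[\S6.6]{GR}. By its definition, the property passes to algebraic extensions.
\end{itemize}

\section{A local-to-global principle for symbols}

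In this section, $K$ is of type (L) or (F), $\ell$ is any prime, and $Z$ is a non-empty $K$-scheme of finite type. We prove the following statement.

\begin{theorem}\label{LG}
Let $q\in\{0,1\}$, $\beta\in\K_q(K)$ and $a\in K^\times$. Assume that
\[
\beta\in N_q(Z/F)+\ell\,\K_q(F)
\]
whenever $\theta_\bullet$ is a root system of $-a$, $w\in\cV_{K(\theta_\bullet)}$, and $F$ is an $\ell$-closure of $K(\theta_\bullet)_w$. Then
\[
\{a,\beta\}\in N_{q+1}(Z/K)+\ell\,\K_{q+1}(K).
\]
\end{theorem}

\subsection{Step 1: Locally trivial classes are killed by $\K_1$}

The decomposition into points, open sets and branches used below is the henselian form of the one in \cite{HHK}.

\begin{proposition}\label{cup}
Let $M$ be a finite Galois module over $K$ killed by $\ell$. Let $\xi\in H^i(K,M)$ vanish over $K_w$ for all $w\in\cV_K$. Then $(g)\cup\xi=0$ in $H^{i+1}(K,\mu_\ell\otimes M)$ for every $g\in K^\times$.
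\end{proposition}

\begin{proof}
Let $\mathcal X$ be a model, $Y$ its reduced closed fibre and $j$ the inclusion of its generic point. Put $\cF=(Rj_*M)|_Y$. Proper base change gives $H^*(K,M)=H^*(Y,\cF)$. For $P\in Y$, set $K_P=\Frac\cO^h_{\mathcal X,P}$, so that $H^*(P,\cF)=H^*(K_P,M)$.

\smallskip
\emph{Substep 1: choice of the model.} The generic points of $Y$ define elements of $\cV_K$. Hence $\xi$ vanishes on a dense open subset of $Y$. So only finitely many points $P$, all closed, satisfy $\xi_{K_P}\ne0$. Call them bad.

Blow up the bad points and repeat. Bad points map to bad points. If the process never stops, we therefore get an infinite chain of bad points $P_n$. The union of their local rings is the ring of some $w\in\cV_K$ \cite{Abh}, and $K_w=\varinjlim K_{P_n}$. Then $\xi$ vanishes over some $K_{P_n}$, a contradiction. We may thus assume that there is no bad point.

\smallskip
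\emph{Substep 2: $\xi$ is a sum of boundaries.} Choose a dense regular open subset $u\colon U\hookrightarrow Y$ on which $\xi$ vanishes. A \emph{branch} at $P\in Y\setminus U$ is a pair $x=(P,v)$, where $v$ is a component of $Y$ through $P$. It defines a valuation of rank two on $K$, refining the discrete valuation $v$. Let $K_x$ be its henselization. This field contains $K_P$ and $K_v$.

The cone of $u_!u^*\cF\to Ru_*u^*\cF$ is supported on $Y\setminus U$, and its cohomology is $\bigoplus_xH^*(K_x,M)$. We obtain an exact sequence
\[
\bigoplus_xH^{r-1}(K_x,M)\longrightarrow H^r(Y,u_!u^*\cF)\longrightarrow H^r(U,\cF).
\]
Composing the first arrow with the map to $H^r(Y,\cF)$ defines maps
\[
\partial_x\colon H^{r-1}(K_x,M)\longrightarrow H^r(K,M).
\]
They have three properties.
\begin{itemize}
\item[(a)] They commute up to sign with cup product by $(g)$. Indeed, they are functorial for morphisms of complexes of Galois modules.
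\item[(b)] They are unchanged by blowing up points of $Y\setminus U$. Indeed, by proper base change, the direct image under the blow-up identifies the complexes $\cF$ and $u_!u^*\cF$ on the two models.
\item[(c)] If $\eta\in H^{r-1}(K_P,M)$, then $\sum_{x\text{ at }P}\partial_x(\eta)=0$. This follows from the exact sequence attached to $u_!u^*\cF\to\cF\to\cF|_{Y\setminus U}$.
\end{itemize}
Since there is no bad point, $\xi$ lifts to $H^i(Y,u_!u^*\cF)$. The lift has image $\xi|_U=0$ in $H^i(U,\cF)$. Hence
\[
\xi=\sum_x\partial_x(\eta_x),\qquad \eta_x\in H^{i-1}(K_x,M).
\]

\smallskip
\emph{Substep 3: moving across a node.} By (a), it suffices to show that $\partial_x((g)\cup\eta_x)=0$ for each $x=(P,v)$.

Blow up $P$, then the point of the strict transform of $v$ above $P$, and so on. The field $K_x$ is the direct limit of the fields attached to these points. By (b), we may therefore assume that $\eta_x$ comes from a class $\eta$ over $K_P$, and that $P$ has exactly two branches $x=(P,v)$ and $x'=(P,v')$.

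As $K$ has characteristic $0$, the $\ell$-th powers are open in $K_v^\times$ and in $K_{v'}^\times$, even when $\ell=p$. Weak approximation provides $g'\in K^\times$ such that $g'/g$ is an $\ell$-th power in $K_v$ and $g'$ is an $\ell$-th power in $K_{v'}$. Applying (c) to the module $\mu_\ell\otimes M$, we get
\[
\partial_x((g)\cup\eta)=\partial_x((g')\cup\eta)=-\partial_{x'}((g')\cup\eta)=0.\qedhere
\]
\end{proof}

\subsection{Step 2: Proof of Theorem \ref{LG}}

Let $G=\mathrm{Gal}(\overline K/K)$. Identify a valuation with its ring. Then $\cV_{\overline K}$ is a closed subset of $\{0,1\}^{\overline K}$, on which $G$ acts continuously. The stabilizers are the decomposition groups. We use the following remark:
\begin{itemize}
\item[$(*)$] If $G$ acts continuously on a profinite set and $H\subset G$ is an open subgroup, then the set of points whose stabilizer lies in $H$ is open.
\end{itemize}
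It holds because $G\setminus H$ is compact.

Let $\Theta_j$ be the set of roots of $T^{\ell^j}+a$ in $\overline K$. Put
\[
\mathcal W_j=\cV_{\overline K}\times\Theta_j,\qquad \mathcal W=\varprojlim\mathcal W_j .
\]
For $y=(w,\theta_\bullet)\in\mathcal W$, the fixed field of $\Stab(y)$ is $K(\theta_\bullet)_w$. The relation assumed in the theorem holds over a finite extension of this field of degree prime to $\ell$. By taking norms, it holds over the field itself.

Hence there are an open subgroup $H_y\supset\Stab(y)$ and a finite product $E_y$ of residue fields of closed points of $Z$ such that, over the fixed field of $H_y$, the class of $\beta$ modulo $\ell$ is a norm from $E_y$. For large $j$, the stabilizer of the image of $y$ in $\mathcal W_j$ lies in $H_y$. By $(*)$, the same is true for all points near $y$.

Since $\mathcal W$ is compact, we find one integer $j$ and one finite product $E$ of residue fields of closed points of $Z$ with the following property. For every factor $L$ of $K[T]/(T^{\ell^j}+a)$ and every $w\in\cV_L$, the class of $\beta$ in $\K_q(L_w)/\ell$ is a norm from $E\otimes_KL_w$.

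We now translate norms into cohomology, as in \cite{ILA}. Define $M$ by the exact sequence
\[
0\to M\to(\Z/\ell)[E/K]\to\Z/\ell\to0,
\]
where the middle term is the permutation module of $E$. For $r\le2$ and any field $L'\supset K$, the Merkurjev--Suslin theorem and Shapiro's lemma give an exact sequence
\[
\K_r(E\otimes_KL')/\ell\xrightarrow{\ N\ }\K_r(L')/\ell\xrightarrow{\ \delta\ }H^{r+1}(L',\mu_\ell^{\otimes r}\otimes M).
\]
Thus, for each factor $L$, the class $\delta(\beta_L)$ vanishes at every $w\in\cV_L$. Let $\theta$ be the image of $T$ in $L$. Proposition \ref{cup}, applied over $L$, gives
\[
\delta(\{-\theta,\beta\})=\pm(-\theta)\cup\delta(\beta_L)=0 .
\]
So $\{-\theta,\beta\}\in N_{q+1}(Z/L)+\ell\,\K_{q+1}(L)$. The norm of $-T$ from $K[T]/(T^{\ell^j}+a)$ to $K$ is $a$. Taking norms and summing over the factors proves the theorem. \qed

\subsection{Step 3: Choosing the first entry}

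Call $a\in K^\times$ \emph{small} if every $w\in\cV_K$ satisfies $w(a)>0$ or $Z(K_w)\ne\emptyset$. Call it a \emph{parameter} if $(p,a)$ is a system of parameters of $A$ in case (L), and if $a$ is non-constant in case (F).

\begin{lemma}\label{gen}
The group $K^\times$ is generated by small elements. The group $\K_2(K)$ is generated by the symbols $\{a,b\}$ in which $a$ is a small parameter.
\end{lemma}

\begin{proof}
\emph{Case (L).} The non-zero elements of $\mathfrak m$ are small and generate $K^\times$.

Let $B$ be the semilocalization of $A$ at the height one primes containing $p$. It is a principal ideal domain with infinite residue fields. Every unit of $B$ is a quotient of two parameters. The group $K^\times$ is generated by $B^\times$ and by generators $\pi_1,\dots,\pi_s$ of the maximal ideals of $B$. It therefore suffices to write $\{\pi_i,\pi_j\}$ in terms of symbols having an entry in $B^\times$.

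For $i=j$, this symbol is $\{-1,\pi_i\}$. For $i\ne j$, choose $\lambda\in B^\times$ such that $u=\pi_i+\lambda\pi_j$ is a unit, and expand the Steinberg relation $\{\pi_i/u,\lambda\pi_j/u\}=0$.

\smallskip
\emph{Case (F).} Let $C$ be the regular projective curve with function field $K$. A closed point of $Z$ defines a finite cover $C'\to C$. Choose a non-constant $h\in K$ and a point of $C'$, over a finite extension $k'$ of $\Frac A$, at which $h$ is \'etale. By the implicit function theorem, we can move this point in $C'(k')$ so that the value of $h$ generates $k'$. It then has the same residue field as its image $P\in C$. Hence $Z$ has a point over the henselization of $K$ at $P$.

Let $g$ be a non-constant function that is regular outside $P$. The sets
\[
\{w\in\cV_{\overline K}\mid w(p^Ng)\le0\}
\]
are closed and decrease with $N$. If $w$ lies in all of them, then $g\notin\cO_w[1/p]$. So $w|_K$ refines the valuation at $P$, and $Z(K_w)\ne\emptyset$. By $(*)$ and compactness, $p^Ng$ is small for all large $N$. These elements generate $K^\times$, which proves both assertions.
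\end{proof}

\section{On the $C_1^2$ property}

We prove the following generalization of Main Theorem \ref{A}.

\begin{theorem}\label{strong}
Let $K$ be of type (L) or (F), with $k$ finite. Let $\ell$ be any prime and let $Z$ be an $\ell$-admissible $K$-scheme. Then $\K_2(K)/N_2(Z/K)$ is killed by an integer prime to $\ell$.
\end{theorem}

\subsection{Proof of Theorem \ref{strong}}

\subsubsection{Step 1: Fields over which admissible schemes have points}

Say that an $\ell$-special field $F$ has property (E) if every $\ell$-admissible $F$-scheme has a rational point.

\begin{lemma}\label{E}
An $\ell$-special field $F$ has property \textup{(E)} in each of the following cases.
\begin{itemize}
\item[(i)] $F$ is algebraic over $\F_p$.
\item[(ii)] $F$ is henselian of finite rank with divisible value group, and its residue field has property \textup{(E)} and characteristic different from $\ell$.
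\item[(iii)] $\ell=p$, and $F$ is henselian of rank one, of mixed characteristic $(0,p)$, and deeply ramified.
\end{itemize}
\end{lemma}

\begin{proof}
Over an $\ell$-special field, a zero-cycle of degree prime to $\ell$ yields a rational point. So (i) follows from (R1).

For (ii), we argue as in \cite{GK}. By induction we may assume that the rank is one. The field $F$ is tame. Let $Z$ be $\ell$-admissible. The group $G_0(Z)$ is generated by the structure sheaves of integral closed subschemes. Choose such a subscheme, of minimal dimension, with Euler characteristic prime to $\ell$.

By minimality, its normalization $X$ also has $\chi(X,\cO_X)$ prime to $\ell$. The degree of $H^0(X,\cO_X)$ over $F$ divides this integer, so $X$ is geometrically integral. The special fibre of any flat proper model of $X$ has the same Euler characteristic, and hence has a rational point. We conclude by (R2).

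For (iii), we first show that a $p$-special field $\kappa$ of characteristic $p$ is strongly $C_1^0$. We use the classical action of Frobenius on $G_0$ (compare \cite{Sou}). Let $X$ be proper of dimension $e$ over $\kappa$, and let $\varphi$ be its absolute Frobenius. Since $\kappa$ is perfect, $\varphi$ is finite and $\varphi_*$ preserves Euler characteristics. Moreover, $\varphi_*$ acts as $p^i$ on the $i$-th graded piece of the filtration of $G_0(X)$ by dimension of support.

So, for a coherent sheaf $\mathcal E$, the class
\[
\prod_{i=1}^e(\varphi_*-p^i)[\mathcal E]
\]
is represented by a zero-cycle of degree $\chi(X,\mathcal E)\prod_{i=1}^e(1-p^i)$. The index of $X$ is a power of $p$, so it divides $\chi(X,\mathcal E)$. The same argument applies over the finite extensions of $\kappa$.

Now the completion $\widehat F$ is $p$-special, and it is perfectoid by (R5). Its ultrapower in (R4) is $p$-special too, and so is the residue field provided there. By (R3), this ultrapower is strongly $C_1^0$. A $p$-admissible $F$-scheme thus has a point over the ultrapower, and hence over $\widehat F$. Finally, a henselian field of rank one and characteristic $0$ is existentially closed in its completion.
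\end{proof}

\begin{lemma}\label{kummer}
Let $F$ be a field of characteristic $0$, let $Z$ be of finite type over $F$, and let $b\in F^\times$. If $Z(F(c_\bullet))\ne\emptyset$ for every root system $c_\bullet$ of $-b$, then $b\in N_1(Z/F)$.
\end{lemma}

\begin{proof}
The set of root systems is compact. Hence, for some $j$, the scheme $Z$ has a point over every factor of $F[T]/(T^{\ell^j}+b)$. The norm of $-T$ is $b$.
\end{proof}

\subsubsection{Step 2: Kummer towers are deeply ramified}

In this step $\ell=p$. The use of differentials to measure ramification goes back to Fontaine \cite{Fon}.

\begin{proposition}\label{deep}
Let $F$ be a henselian field of rank one and mixed characteristic $(0,p)$. Let $S$ be one of the rings $\Z_p$, $\Z_p[t]$, $\Z_p[[t]]$. Assume that $S\subset\cO_F$ and that $F$ is algebraic over $\Frac S$. In the last two cases, assume also that $F$ contains a root system of $t$.
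\begin{itemize}
\item[(i)] If a root system $c_\bullet$ of some $c\in F^\times$ is not contained in $F$, then $F(c_\bullet)$ is deeply ramified.
\item[(ii)] Either $F$ is deeply ramified, or $F^\times$ is generated by the elements $b$ such that $-b$ has no root system in $F$.
\end{itemize}
\end{proposition}

\begin{proof}
Write $\overline\cO=\cO_{\overline F}$. Put $S_\infty=\Z_p[\mu_{p^\infty}]$ if $S=\Z_p$. Otherwise put
\[
S_\infty=S\otimes_{\Z_p[t]}\Z_p[\mu_{p^\infty}][t^{1/p^\infty}].
\]
Map $S_\infty$ to $\overline\cO$, using the given root system of $t$.

Both $S_\infty$ and $\overline\cO$ are $p$-torsion free and have perfectoid $p$-adic completions. By \cite[Lemma 3.14]{BMS}, $p$ acts invertibly on their relative cotangent complex, and hence on $\Omega_{\overline\cO/S_\infty}$. On the other hand, $\overline\cO[1/p]=\overline F$ is algebraic over $\Frac S$, so this module vanishes after inverting $p$. Therefore it is zero.

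The roots of $t$ lie in $F$. It follows that
\[
\Omega:=\Omega_{\overline\cO/\cO_F}
\]
is generated by the differentials of the $p$-power roots of unity. In particular, $\Omega$ is an increasing union of cyclic modules over a valuation ring. So its submodules are totally ordered by inclusion.

We prove (i). Replacing $c_\bullet$ by its inverse, we may assume that $c\in\cO_F$. Choose $\sigma\in\mathrm{Gal}(\overline F/F)$ that moves $c_\bullet$, and write $\sigma c_j=\zeta_jc_j$. Then $\zeta_{j+1}^p=\zeta_j$, and the orders of the $\zeta_j$ are unbounded. Hence the elements $\omega_j=d\zeta_j/\zeta_j$ generate $\Omega$, and $p\omega_{j+1}=\omega_j$.

Let $N$ and $N'$ be the kernels of the surjections
\[
\Omega\to\Omega_{\overline\cO/\cO_{F(c_\bullet)}},\qquad
\Omega\to\Omega_{\overline\cO/\cO_{F(\sigma c_\bullet)}}.
\]
Their sum contains
\[
d(\zeta_jc_j)-\zeta_j\,dc_j=\zeta_jc_j\,\omega_j .
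\]
For large $j$, the element $c_j$ divides $p$, so the sum contains $\omega_{j-1}$. Thus $N+N'=\Omega$. As $N$ and $N'$ are comparable, one of them is $\Omega$. So one of the fields $F(c_\bullet)$ and $F(\sigma c_\bullet)$ is deeply ramified. They are isomorphic as valued fields, because $F$ is henselian. This proves (i).

For (ii), let $D\subset F^\times$ be the subgroup of elements having a root system in $F$. The complement of the coset $-D$ generates $F^\times$ unless $F^\times=D\cup(-D)$. In that case the value group is $p$-divisible and Frobenius is surjective on $\cO_F/p$. So $F$ is deeply ramified by (R5).
\end{proof}

\subsubsection{Step 3: Solving the problem locally}

\begin{proposition}\label{local}
Assume that $k$ is finite. Let $a\in K^\times$ be a parameter, let $\theta_\bullet$ be a root system of $-a$, and let $w\in\cV_{K(\theta_\bullet)}$ satisfy $w(a)>0$. Let $F$ be an $\ell$-closure of $K(\theta_\bullet)_w$. Then every $\ell$-admissible $F$-scheme $Z$ satisfies
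\[
F^\times=N_1(Z/F)\cdot F^{\times\ell}.
\]
\end{proposition}

\begin{proof}
Let $\Gamma$ and $\kappa$ be the value group and the residue field of $F$. The group $\Gamma$ is a $\Z_{(\ell)}$-module containing $\Q\,w(a)$. All algebraic extensions of $F$ are $\ell$-special.

\smallskip
\emph{Case 1: $\ell\ne p$ and $\kappa$ is algebraic over $\F_p$.} If $\Gamma$ is divisible, then $Z(F)\ne\emptyset$ by Lemma \ref{E}(i) and (ii).

Otherwise, \eqref{abh} shows that $\Gamma/\ell\Gamma$ has order $\ell$. The elements $b$ with $w(b)\notin\ell\Gamma$ generate $F^\times$. For such $b$, every root system of $-b$ generates a field with divisible value group. We conclude by Lemmas \ref{E} and \ref{kummer}.

\smallskip
\emph{Case 2: $\ell\ne p$ and $\kappa$ is transcendental over $\F_p$.} By \eqref{abh}, $\Gamma\cong\Q$ and $\kappa$ is algebraic over a global function field. All finite extensions of $F$ are unramified. Reduction gives an isomorphism $F^\times/\ell\cong\kappa^\times/\ell$, and likewise for finite extensions, compatibly with norms.

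Suppose that a non-zero character $\lambda\colon\kappa^\times\to\Z/\ell$ kills the image of $N_1(Z/F)$. Call a finite extension $\kappa'/\kappa$ \emph{good} if $\lambda\circ N_{\kappa'/\kappa}\ne0$.

Let $\kappa'$ be good and let $W$ be an $\ell$-admissible $\kappa'$-scheme. Applying (R1) to the global subfields of $\kappa'$, we get $\kappa'^\times=N_1(W/\kappa')\cdot\kappa'^{\times\ell}$. So $W$ has a point over a good extension containing $\kappa'$.

The field $\kappa$ is countable. We can therefore apply this remark, in turn, to all admissible schemes over all the fields that occur. We obtain a tower of good extensions whose union $\kappa_\infty$ has property (E). By Lemma \ref{E}(ii), $Z$ has a point over the extension of $F$ with residue field $\kappa_\infty$. Hence it has a point over a finite extension of $F$ with good residue field. This contradicts the choice of $\lambda$.

\smallskip
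\emph{Case 3: $\ell=p$ and $\cO_F[1/p]=F$.} The rank one coarsening of $w$ is henselian and has residue characteristic $p$. Put $t=-a$. In case (L), the ring $A$ is finite over $\Z_p[[t]]$. In case (F), the field $K$ is finite over $\Q_p(t)$, and $\Z_p[t]\subset\cO_F$. So Proposition \ref{deep} applies to this coarsening.

If $F$ is deeply ramified, then $Z(F)\ne\emptyset$ by Lemma \ref{E}(iii). Otherwise $F^\times$ is generated by elements $b$ such that every root system of $-b$ generates a deeply ramified field. These $b$ lie in $N_1(Z/F)$ by Lemmas \ref{E}(iii) and \ref{kummer}.

\smallskip
\emph{Case 4: $\ell=p$ and $\cO_F[1/p]\ne F$.} This ring defines a henselian valuation $v$ of residue characteristic $0$. Its restriction to $K$ comes from a height one prime of $A$ in case (L), and from a closed point of the curve in case (F). In both cases the restriction is discrete, and its residue field $k'$ is finite over $\Q_p$. So the residue field $F_1$ of $(F,v)$ is algebraic over $\Q_p$, and $v(F^\times)$ is isomorphic to $\Z_{(p)}$ or to $\Q$.

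Suppose that $v(F^\times)\cong\Z_{(p)}$. Then $v(a)=0$. The image of $a$ in $k'$ has positive $p$-adic valuation, since $w(a)>0$. The reduction of $\theta_\bullet$ is therefore not contained in $k'$. By Proposition \ref{deep}(i), $F_1$ is deeply ramified. The elements $b$ with $v(b)\notin p\,v(F^\times)$ generate $F^\times$. For such $b$, each root system of $-b$ generates a field with divisible value group and deeply ramified residue field. We conclude by Lemma \ref{E}(ii), (iii) and Lemma \ref{kummer}.

Suppose finally that $v(F^\times)\cong\Q$, so that $F^\times/p\cong F_1^\times/p$. If $F_1$ is deeply ramified, then $Z(F)\ne\emptyset$ by Lemma \ref{E}(ii) and (iii). Otherwise, Proposition \ref{deep}(ii) shows that $F^\times/p$ is generated by $v$-units $b$ such that $-\overline b$ has no root system in $F_1$. For such $b$, each root system of $-b$ generates a field with deeply ramified residue field, by Proposition \ref{deep}(i). We conclude by the same two lemmas.
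\end{proof}

\subsubsection{Step 4: Conclusion}

Let $a$ be a small parameter and let $b\in K^\times$. We check the hypothesis of Theorem \ref{LG} for $\beta=b$. At a valuation with $w(a)>0$, it is Proposition \ref{local}. At any other valuation, $Z$ has a point over the henselization, because $a$ is small. Hence
\[
\{a,b\}\in N_2(Z/K)+\ell\,\K_2(K).
\]
By Lemma \ref{gen}, the quotient $\K_2(K)/N_2(Z/K)$ is $\ell$-divisible. It is also killed by the degree of a closed point of $Z$. It is therefore killed by an integer prime to $\ell$. \qed

\subsection{Proof of Main Theorem \ref{A}}
Every finite extension $L$ of $\Frac\Z_p[[t]]$ is of type (L), with finite residue field. A hypersurface $Z\subset\mathbb P^n_L$ of degree $d\le n$ is $\ell$-admissible for all $\ell$. Theorem \ref{strong} gives $N_2(Z/L)=\K_2(L)$. \qed

\smallskip
The same argument applies to every proper scheme with $\chi(Z,\cO_Z)=1$, for instance to smooth projective rationally connected varieties.

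\section{On the $C_2^1$ and $C_1^1$ properties}

Put $r=2$ if $k$ is finite, and $r=1$ if $k$ is algebraically closed. Main Theorem \ref{B} is case (L) of the following statement.

\begin{theorem}\label{largep}
For each $d\ge1$ there is an integer $p_0(d)$ with the following property. If $K$ is of type (L) or (F) with $p>p_0(d)$, then every hypersurface $Z\subset\mathbb P^n_K$ of degree $d$ with $d^r\le n$ satisfies $N_1(Z/K)=K^\times$.
\end{theorem}

\subsection{Step 1: Companions in equal characteristic}

\begin{lemma}\label{companion}
Let $\ell\ne p$ and $a\in K^\times$. Let $\theta_\bullet$ be a root system of $-a$, let $w\in\cV_{K(\theta_\bullet)}$ satisfy $w(a)>0$, and let $F$ be an $\ell$-closure of $K(\theta_\bullet)_w$. Then there is a henselian field $F'$ that is $C_r$ in Lang's sense and has the same value group and residue field as $F$.
\end{lemma}

\begin{proof}
Let $M$ be an $\ell$-closure of $k((s))(s^{1/\ell^\infty})$. It is tame with value group $\Q$. If $k$ is algebraically closed, so is $M$. If $k$ is finite, $M$ has property (E) by Lemma \ref{E}(i) and (ii), and so it is $C_1$. By the theorems of Lang and Nagata \cite{Lang,Nag}, every algebraic extension of $M$ or of $M(u)$ is $C_r$.

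Let $\Gamma$ and $\kappa$ be the value group and the residue field of $F$. Identify the value group of $M$ with $\Q\,w(a)\subset\Gamma$. The residue field of $M$ is an $\ell$-closure of $k$, and it embeds in the $\ell$-special field $\kappa$. By \eqref{abh}, there are three cases.
\begin{itemize}
\item If $\kappa/k$ is transcendental, take $M(u)$ with the Gauss valuation.
\item If $\Gamma$ has rational rank two, take $M(u)$ with the monomial valuation that gives $u$ a value in $\Gamma\setminus\Q\,w(a)$.
\item Otherwise, take $M$.
\end{itemize}
In each case, $\Gamma$ is torsion over the value group of the chosen field, and $\kappa$ is algebraic over its residue field. Such extensions of the value group and the residue field can be realized by an algebraic extension. Let $F'$ be the henselization of that extension.
\end{proof}

\subsection{Step 2: Proof of Theorem \ref{largep}}

We use the Ax--Kochen--Ershov principle \cite{AK} in its uniform form. For each sentence $\phi$ there is a bound $p(\phi)$ with the following property: two henselian fields with isomorphic value groups, and with isomorphic residue fields of characteristic greater than $p(\phi)$, agree on $\phi$. This follows from the case of residue characteristic $0$ by taking ultraproducts.

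For $r=1,2$, let $\phi_r$ be the sentence stating that every form of degree $d$ in $d^r+1$ variables has a non-trivial zero. Set
\[
p_0(d)=\max\{d,\,p(\phi_1),\,p(\phi_2)\}.
\]

The hypersurface $Z$ has a closed point of degree at most $d$. So it suffices to prove that $K^\times/N_1(Z/K)$ is $\ell$-divisible for each prime $\ell\le d$. Such a prime is different from $p$.

Let $a\in K^\times$ be small, and let $F$ be one of the fields in Theorem \ref{LG}, attached to a valuation $w$. If $w(a)>0$, then $F$ satisfies $\phi_r$ by Lemma \ref{companion}, and so $Z(F)\ne\emptyset$. If $w(a)\le0$, then $Z(F)\ne\emptyset$ because $a$ is small. Theorem \ref{LG}, with $q=0$ and $\beta=1$, gives
\[
a\in N_1(Z/K)\cdot K^{\times\ell}.
\]
Small elements generate $K^\times$ by Lemma \ref{gen}, which finishes the proof. \qed

\begin{thebibliography}{HHK}
\bibitem[Abh]{Abh} S. Abhyankar, \emph{On the valuations centered in a local domain}, Amer. J. Math. 78 (1956).
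\bibitem[AK]{AK} J. Ax and S. Kochen, \emph{Diophantine problems over local fields I}, Amer. J. Math. 87 (1965); Yu. Ershov, \emph{On the elementary theory of maximal normed fields}, Dokl. Akad. Nauk SSSR 165 (1965).
\bibitem[BMS]{BMS} B. Bhatt, M. Morrow and P. Scholze, \emph{Integral $p$-adic Hodge theory}, Publ. Math. IH\'ES 128 (2018).
\bibitem[CTM]{CTM} J.-L. Colliot-Th\'el\`ene and D. Madore, \emph{Surfaces de del Pezzo sans point rationnel sur un corps de dimension cohomologique un}, J. Inst. Math. Jussieu 3 (2004).
\bibitem[ELW]{ELW} H. Esnault, M. Levine and O. Wittenberg, \emph{Index of varieties over Henselian fields and Euler characteristics of coherent sheaves}, J. Algebraic Geom. 24 (2015).
\bibitem[Fon]{Fon} J.-M. Fontaine, \emph{Formes diff\'erentielles et modules de Tate des vari\'et\'es ab\'eliennes sur les corps locaux}, Invent. Math. 65 (1982).
\bibitem[Gam]{Gam} F. Gambardella, \emph{Kato--Kuzumaki's properties for function fields over higher local fields}, arXiv:2504.13100.
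\bibitem[GK]{GK} F. Gambardella and K. Kartas, \emph{Transfer principles and the Kato--Kuzumaki conjecture}, arXiv:2603.01815.
\bibitem[GO]{GO} O. Gabber and F. Orgogozo, \emph{Sur la $p$-dimension des corps}, Invent. Math. 174 (2008).
\bibitem[GR]{GR} O. Gabber and L. Ramero, \emph{Almost ring theory}, Lecture Notes in Math. 1800, Springer, 2003.
\bibitem[HHK]{HHK} D. Harbater, J. Hartmann and D. Krashen, \emph{Local-global principles for Galois cohomology}, Comment. Math. Helv. 89 (2014).
\bibitem[ILA]{ILA} D. Izquierdo and G. Lucchini Arteche, \emph{On Kato and Kuzumaki's properties for the Milnor $\K_2$ of function fields of $p$-adic curves}, Algebra Number Theory 18 (2024).
\bibitem[Izq]{Izq} D. Izquierdo, \emph{On a conjecture of Kato and Kuzumaki}, Algebra Number Theory 12 (2018).
\bibitem[JK]{JK} F. Jahnke and K. Kartas, \emph{Beyond the Fontaine--Wintenberger theorem}, J. Amer. Math. Soc. 38 (2025).
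\bibitem[Kar]{Kar} K. Kartas, \emph{On geometrically $C_1$ fields}, arXiv:2407.19986.
\bibitem[KK]{KK} K. Kato and T. Kuzumaki, \emph{The dimension of fields and algebraic $K$-theory}, J. Number Theory 24 (1986).
\bibitem[Lang]{Lang} S. Lang, \emph{On quasi algebraic closure}, Ann. of Math. 55 (1952).
\bibitem[Lip]{Lip} J. Lipman, \emph{Desingularization of two-dimensional schemes}, Ann. of Math. 107 (1978).
\bibitem[Mer]{Mer} A. Merkurjev, \emph{Simple algebras and quadratic forms}, Izv. Akad. Nauk SSSR Ser. Mat. 55 (1991).
\bibitem[Nag]{Nag} M. Nagata, \emph{Note on a paper of Lang concerning quasi algebraic closure}, Mem. Coll. Sci. Univ. Kyoto Ser. A Math. 30 (1957).
\bibitem[Sou]{Sou} C. Soul\'e, \emph{Op\'erations en $K$-th\'eorie alg\'ebrique}, Canad. J. Math. 37 (1985).
\bibitem[Wit]{Wit} O. Wittenberg, \emph{Sur une conjecture de Kato et Kuzumaki concernant les hypersurfaces de Fano}, Duke Math. J. 164 (2015).
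\end{thebibliography}

\end{document}
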